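# Polyhedral surfaces with n vertices and genus of order n^{3/2}

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every k ≥ 2 we construct a triangulated closed surface, embedded in ℝ³ with flat faces, that has 6k(k+1) vertices and genus 2k³−2k+1. The genus of a polyhedral surface with n vertices can therefore grow like n^{3/2}. The previous record, of order n log n, dates from 1983, and Ziegler asked whether it is best possible. By a separate construction we show that n points in ℝ³ can span Ω(n^{8/5}) pairwise almost disjoint triangles. This improves the bound Ω(n^{3/2}) of Károlyi and Solymosi.

## 1. Introduction

A *polyhedral surface* is a closed connected surface in ℝ³ made of finitely many convex polygons, any two of which meet in a common edge, in a common vertex, or not at all. Let g(n) be the largest genus of a polyhedral surface with at most n vertices.

### Previous results

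Euler's formula gives g(n) ≤ (n−3)(n−4)/12. For abstract triangulations this is essentially attained, by the Map Color Theorem [R].

For surfaces in ℝ³, the best known lower bound has been g(n) = Ω(n log n), proved by McMullen, Schulz and Wills [MSW] in 1983. They realized every genus g ≥ 2 with O(g/log g) vertices, and they gave an example of genus 577 with 576 vertices. Ziegler [Z] found another construction of order n log n. He posed the problem of showing that this order is best possible or improving it. See also [JJST, §5.2] and [SW, §1.1].

A related problem is due to Kalai and, independently, Ziegler; see [KS], [SW] and [SZ, Problem 2]. Two triangles are *almost disjoint* if they are disjoint or meet exactly in a common vertex. Let f(n) be the largest number of pairwise almost disjoint triangles spanned by at most n points of ℝ³. The best known bounds have been f(n) = Ω(n^{3/2}), due to Károlyi and Solymosi [KS], and the trivial f(n) = O(n²).

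A triangulated surface of genus g has at least 4g faces, and one can choose a quarter of them with no two sharing an edge. Hence g(n) ≤ f(n).

### New results

**Theorem 1.** For every integer k ≥ 2 there is a triangulated polyhedral surface in ℝ³ that has 6k(k+1) vertices, all of degree 4k+2, and genus 2k³−2k+1.

For example, k = 4 gives genus 121 with 120 vertices.

**Corollary 2.** Every genus g is realized by a polyhedral surface with at most (54g²)^{1/3} + O(g^{4/9}) vertices, as g → ∞. In particular,

$$g(n)\ \ge\ (1-o(1))\,\frac{n^{3/2}}{\sqrt{54}}.$$

This answers Ziegler's question: n log n falls short by a power of n.

Theorem 1 reaches the Károlyi–Solymosi exponent, so one might hope to prove it optimal by showing that f(n) = O(n^{3/2}). That bound is false.

**Theorem 3.** For every integer L ≥ 1 we have f(22L⁵) ≥ L⁸. Hence f(n) = Ω(n^{8/5}).

We do not determine the exact order of g(n) or f(n). The known upper bounds for both remain quadratic.

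### Method

Our starting point is the shell construction used by Gévay, Schulte and Wills [GSW]. They describe Grünbaum's polyhedron of genus 5 as two shells that use the same vertices and are glued along their rims. In the same way, they describe vertex-transitive tori of Grünbaum and Shephard as two differently twisted shells spanned between the same two polygons.

We span N shells between the same two N-gons. Each shell is a disc with about √(8N) triangles. Its rim zigzags between the two polygons, and it needs only one vertex of its own. A lattice tiling of a torus prescribes how the rims are glued.

To keep the shells apart, we put them in star-shaped regions of the join of the two polygons. This device is due to Nevo, Santos and Wilson [NSW], who coned Aztec diamonds in the join of two paths to obtain 4-polytopes with Θ(n^{3/2}) non-simplicial facets. Two further ingredients are needed here. One is a tiling that makes every vertex link a single cycle (Section 2). The other is a placement that lets the cyclic structure close up in ℝ³ (Sections 3 and 4).

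Section 5 proves Theorem 3 and can be read independently.

## 2. The abstract surface

Fix k ≥ 2 and put N = 2k(k+1). Let

$$\Lambda=\{(p,q)\in\mathbb Z^2:\ p+q\equiv0 \pmod{2k},\quad p-q\equiv 0\pmod{2k+2}\}.$$

This lattice has basis (k,k), (k+1,−k−1). It has index N in ℤ² and contains Nℤ². So the group Λ_N = Λ/Nℤ² has N elements. Since gcd(k,k+1) = 1, each coordinate projection Λ_N → ℤ_N is surjective, and therefore bijective.

The Λ-translates of the rectangle

$$D=\{(x,y)\in\mathbb R^2:\ |x+y|\le k,\ \ |x-y|\le k+1\}$$

tile the plane. They induce a tiling of the torus ℝ²/Nℤ² by N tiles. Each tile is embedded, because the horizontal and vertical extent of D is 2k+1 < N. The set Π of integer points on the boundary of D consists of the 4k+2 points

$$\pm(i,\,k-i)\quad(0\le i\le k),\qquad \pm(-i,\,k+1-i)\quad(1\le i\le k).\tag{1}$$

Define a simplicial complex M with 3N vertices A_x, C_y, B_λ, where x, y ∈ ℤ_N and λ ∈ Λ_N. Its triangles are

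$$B_\lambda A_xC_y\qquad\text{for }(x,y)\in\lambda+\Pi .$$

The star of B_λ is the *shell* indexed by λ. The link of B_λ is the *rim* of that shell and is denoted Γ_λ.

**Lemma 4.** The complex M is a closed connected surface. All its vertices have degree 4k+2, and χ(M) = 2N(1−k).

*Proof.* We show that every vertex link is one cycle of length 4k+2.

For B_λ we may assume λ = 0, by translation. Consider the path

$$A_0,\ C_k,\ A_{-1},\ C_{-(k-1)},\ A_2,\ C_{k-2},\ \dots,\ A_{(-1)^kk},\ C_0 .$$

Its i-th pair of vertices, for 0 ≤ i ≤ k, has indices (−1)^i·i and (−1)^i(k−i). Its edges use exactly one point from each ± pair in (1). Negating all indices gives a second path, which uses the remaining points. The two paths share only their ends A_0 and C_0. Together they form the link of B_0, a cycle of length 4k+2.

For A_x, consider the vertical circle {x} × ℝ/Nℤ in the torus. It meets exactly those tiles whose centre (p,q) satisfies x−p ∈ {−k,…,k} modulo N. There are 2k+1 such tiles, since the first projection Λ_N → ℤ_N is bijective. Each meets the circle in an arc of positive length with integer endpoints, and these arcs subdivide the circle.

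If the arc in λ+D has endpoints y and y′, then the shell λ contributes the path C_y, B_λ, C_{y′} to the link of A_x. These 2k+1 paths form one cycle. The same argument with horizontal circles applies to C_y.

The complex is connected, because A_x and A_{x+1} always have a common neighbour B_λ, and every vertex lies in a triangle with some A_x. Finally, M has N(4k+2) triangles, so χ(M) = 3N − N(2k+1). ∎

It remains to embed M in ℝ³. A closed surface in ℝ³ is orientable, so its genus will be 1+N(k−1) = 2k³−2k+1.

## 3. Two linked polygons

For four points of ℝ³ write

$$[P_0,P_1,P_2,P_3]=\det(P_1-P_0,\ P_2-P_0,\ P_3-P_0).$$

This bracket is alternating, and it is affine in each argument.

### Two triangles

Use coordinates (X,Y,Z), and put

$$U_0=(-1,0,2),\qquad U_1=(0,0,-1),\qquad U_2=(1,0,2),$$
$$V_0=(0,1,-2),\qquad V_1=(0,0,1),\qquad V_2=(0,-1,-2).$$

Subscripts of U and V are taken modulo 3. Note that V_1 lies in the plane Y = 0 of the U's, and U_1 lies in the plane X = 0 of the V's. Direct calculation gives

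$$[U_i,U_{i+1},V_j,V_{j+1}]=2\qquad\text{for all }(i,j)\ne(2,2).\tag{2}$$

The eight tetrahedra in (2) triangulate the tetrahedron U_2U_0V_2V_0. (This is the Schlegel diagram of the free sum of two triangles.) Explicitly, the large tetrahedron consists of the points with

$$Z=2|X|-2|Y|+s\,(1-|X|-|Y|),\qquad |X|+|Y|\le1,\quad |s|\le2 .$$

It is divided as follows.

- The part |s| ≤ 1 is split by the signs of X and Y into the four tetrahedra with i, j ≠ 2.
- The part s ≤ −1 is split by the sign of X into the two tetrahedra with j = 2.
- The part s ≥ 1 is split by the sign of Y into the two tetrahedra with i = 2.

### Subdividing the triangles

Place distinct points A_x, x ∈ ℤ_N, in cyclic order on the boundary of the triangle U_0U_1U_2. Place distinct points C_y in cyclic order on the boundary of V_0V_1V_2. Require that

$$A_0=U_0,\quad A_k=U_1,\quad A_{-1}=U_2,\qquad C_{k+1}=V_0,\quad C_0=V_1,\quad C_k=V_2.\tag{3}$$

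To specify the spacing, partition ℤ_N into three cyclically consecutive blocks in two ways:

$$I_0=\{0,\dots,k-1\},\quad I_1=\{k,\dots,N-k-1\},\quad I_2=\{N-k,\dots,N-1\},$$
$$J_0=\{k+1,\dots,2k\},\quad J_1=\{2k+1,\dots,N\},\quad J_2=\{1,\dots,k\}.$$

Each block has at least k elements. Choose ρ > 0 so that the eight brackets in (2) stay positive when their arguments move by at most ρ. Put A_x within distance ρ of U_i for x ∈ I_i, and put C_y within distance ρ of V_j for y ∈ J_j.

This is compatible with (3). The points of I_0 lie on U_0U_1, and those of I_1 and I_2 lie on U_1U_2. The points of J_0 and J_1 lie on V_0V_1, and those of J_2 lie on V_1V_2. The sides U_2U_0 and V_2V_0 are not subdivided.

Each tetrahedron in (2) is the join of two skew segments. Subdividing these segments subdivides the eight tetrahedra compatibly. We obtain a geometric simplicial complex K in ℝ³ whose tetrahedra are

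$$A_xA_{x+1}C_yC_{y+1},\qquad (x,y)\in\mathbb Z_N^2\setminus\{(-1,k)\}.$$

We represent this tetrahedron by the unit square [x,x+1] × [y,y+1] of the torus. Its four triangles correspond to the four sides of the square, and the edge A_xC_y corresponds to the point (x,y). Call the square [−1,0] × [k,k+1] and its translates by Nℤ² *exceptional*.

**Lemma 5.** Let x < x′ ≤ x+k and y < y′ ≤ y+k be integers. If [x,x′] × [y,y′] contains no exceptional square, then

$$[A_x,A_{x'},C_y,C_{y'}]>0 .$$

*Proof.* Every block has at least k elements, so x′ lies in the block of x or in the next block.

In the first case, A_x and A_{x′} lie in this order on a side U_iU_{i+1} with i ≠ 2. Replacing them by U_i and U_{i+1} multiplies the bracket by a positive number.

In the second case, they lie within ρ of U_i and U_{i+1} respectively, for some i. Here i = 2 only if [x,x′] contains a translate of [−1,0] by a multiple of N.

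Treat y and y′ in the same way, obtaining an index j. The hypothesis gives (i,j) ≠ (2,2). The claim follows from (2) and the choice of ρ. ∎

The next lemma controls where the corners (3) fall relative to the tiles.

**Lemma 6.** Let λ = (p,q) ∈ Λ. The square λ+[−k,k]² contains no exceptional square. Moreover, at least one of the following holds.

- (i) The points C_{q−k},…,C_{q+k} are collinear.
- (ii) The points C_{q−k},…,C_q are collinear, the points C_q,…,C_{q+k} are collinear, and C_q lies in the plane of the A's.
- (i′) or (ii′): the same statements with (A,p) and (C,q) interchanged.

*Proof.* First we show that the only points of Λ in the box

$$H=[-k,\,2k-1]\times[1-k,\,2k]$$

are (0,0) and (k,k). A point of Λ ∩ H has p+q ∈ {0, 2k} and p−q ∈ {0, ±(2k+2)}. The four other solutions are (k+1,−k−1), (−k−1,k+1), (2k+1,−1) and (−1,2k+1). None of them lies in H.

Suppose that λ+[−k,k]² contains an exceptional square. After translating by an element of Nℤ², we have −k ≤ p ≤ k−1 and 1 ≤ q ≤ 2k. This range lies in H and contains neither (0,0) nor (k,k), a contradiction.

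Now suppose that (i) and (i′) both fail. By (3), after translating by an element of Nℤ² we have

- |p−x| < k for some x ∈ {−1,0,k}, and
- |q−y| < k for some y ∈ {0,k,k+1}.

Thus λ ∈ H. If λ = (0,0), the only corner among the points C_y with |y−q| < k is C_0 = V_1, so (ii) holds. If λ = (k,k), the only corner among the points A_x with |x−p| < k is A_k = U_1, so (ii′) holds. ∎

## 4. Embedding the shells

### A solid for each shell

Let Ω be the union of the unit squares [i,i+1] × [j,j+1], with i, j ∈ ℤ, such that

$$-k\le i+j\le k-1,\qquad |i-j|\le k.\tag{4}$$

It is symmetric under exchanging the coordinates. Its columns are [i,i+1] × [ℓ_i, r_i] for −k ≤ i ≤ k−1, where

$$\ell_i=|i|-k,\qquad r_i=\min(k-i,\ k+1+i).$$

Its rows are [ℓ_i, r_i] × [i,i+1]. Observe that

$$-k\le \ell_i\le0<r_i\le k,\qquad\text{and }\ \ell_i=0\ \text{ only for } i=-k.\tag{5}$$

Since Ω ⊂ [−k,k]², Lemma 6 shows that every unit square of λ+Ω represents a tetrahedron of K. Let K_λ ⊂ ℝ³ be the union of these tetrahedra.

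In (4), the sum i+j takes only 2k consecutive values and the difference i−j takes only 2k+1. So distinct Λ-translates of Ω have no unit square in common. Each K_μ is the closure of its interior, and therefore

$$\operatorname{int}K_\lambda\cap K_\mu=\varnothing\qquad\text{for }\lambda\ne\mu\text{ in }\Lambda_N.\tag{6}$$

A *boundary triangle* of K_λ is a triangle of K that belongs to exactly one tetrahedron of K_λ. These triangles lie in the topological boundary ∂K_λ. They correspond to the two ends of each column and each row of λ+Ω. There are no identifications among these ends on the torus, since 2k < N.

We claim that

$$\Gamma_\lambda\subset\partial K_\lambda .\tag{7}$$

It suffices to see that every point in (1) is a corner of a column or row of Ω:

- (i, k−i), for 0 ≤ i < k, is the top left corner of column i;
- (k,0) is the bottom right corner of row 0;
- (−i, i−k), for 0 ≤ i ≤ k, is the bottom left corner of column −i;
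- (−i, k+1−i), for 1 ≤ i ≤ k, is the top left corner of column −i;
- (i, i−k−1), for 1 ≤ i ≤ k, is the bottom right corner of column i−1.

So every edge of Γ_λ is an edge of a boundary triangle, which proves (7).

### The apex of each shell

**Lemma 7.** For each λ there is a point B_λ ∈ int K_λ such that, for every z ∈ ∂K_λ, the half-open segment [B_λ, z) lies in int K_λ.

*Proof.* Let λ = (p,q), and write a_i = A_{p+i} and c_i = C_{q+i}. For −k ≤ i ≤ k−1 define affine functions of P ∈ ℝ³ by

$$F_i^-(P)=[a_i,a_{i+1},c_{\ell_i},P],\qquad F_i^+(P)=[a_i,a_{i+1},P,c_{r_i}],$$
$$G_i^-(P)=[a_{\ell_i},P,c_i,c_{i+1}],\qquad G_i^+(P)=[P,a_{r_i},c_i,c_{i+1}].$$

There is one function for each boundary triangle. It vanishes on that triangle, and by Lemma 5 it is positive on the side of the adjacent tetrahedron of K_λ. Lemmas 5 and 6, together with (5), also give:

- **(F)** Every F-function is positive at c_0, except $F_{-k}^-$, which is zero at c_0 and positive at c_1.
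- **(G)** Every G-function is positive at a_0, except $G_{-k}^-$, which is zero at a_0 and positive at a_1.

We order the four points a_0, a_1, c_0, c_1 as P_0, P_1, P_2, P_3 so that, for each of our functions, its first nonzero value along this list exists and is positive.

In case (i) of Lemma 6, all G-functions vanish at c_0 and c_1. By (F) and (G), the order (c_0, c_1, a_0, a_1) works.

In case (ii), all G-functions vanish at c_0, because c_0, c_i, c_{i+1} are collinear. Also $F_{-k}^-$ vanishes at c_0, a_0 and a_1, because c_0 lies in the plane of the A's. By (F) and (G), the order (c_0, a_0, a_1, c_1) works.

Cases (i′) and (ii′) follow by interchanging a with c and F with G.

For small ε > 0, all our functions are therefore positive at

$$B_\lambda=\frac{P_0+\varepsilon P_1+\varepsilon^2P_2+\varepsilon^3P_3}{1+\varepsilon+\varepsilon^2+\varepsilon^3}.$$

They remain positive on some open ball O around B_λ.

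Take a generic segment from a point z ∈ int K_λ to a point P ∈ O, so that it misses all edges of K. It can leave K_λ only by crossing a boundary triangle from the positive side to the negative side. The corresponding affine function would then be negative at P, which is false. So the segment lies in K_λ.

Taking limits, the same holds for all z ∈ K_λ and P ∈ O. Thus K_λ contains the convex hull of O ∪ {z} for every z ∈ K_λ, and the lemma follows. ∎

### Proof of Theorem 1

Map the vertices A_x, C_y, B_λ of M to the points with the same names, and extend linearly over each triangle. We check that this map is injective.

The union of the rims is a subgraph of the geometric complex K, so the map is injective there.

Every other point of M lies in exactly one shell, say that of λ. By (7) and Lemma 7, its image lies in int K_λ. By (6) and (7), this open set misses all the rims and all the other shells.

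Within one shell, two distinct points z, z′ of Γ_λ cannot lie on the same ray from B_λ. Otherwise the nearer one would lie in int K_λ by Lemma 7, contradicting (7). So the cone from B_λ over Γ_λ is embedded.

Hence M is embedded, and Lemma 4 gives the stated degrees and genus. ∎

A linear embedding of a finite simplicial complex remains an embedding under small perturbations of the vertices. We may therefore also require that the vertices are rational and that no two adjacent faces are coplanar.

### Proof of Corollary 2

Let ν(g) be the least number of vertices of a triangulated polyhedral surface of genus g. We first show that

$$\nu(g+g')\le\nu(g)+\nu(g')+9.\tag{8}$$

Place a triangulated surface strictly below a horizontal plane E. Choose a vertical segment that descends from E and first meets the surface at an interior point of a face. Remove a small triangle around that point, homothetic to the face, and triangulate the rest of the face without further vertices. Attach the triangulated vertical tube from the hole up to E, and cap it in E. This adds six vertices, preserves the genus, and gives a surface that meets E in exactly one face.

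Do this to two surfaces. Apply to the second an affine map that exchanges the two sides of E and takes its cap to the cap of the first. Deleting the common cap gives their connected sum, which proves (8).

Polyhedral tori exist, so (8) gives ν(r) = O(r+1). Put g_k = 2k³−2k+1. Given a large g, choose the largest k with g_k ≤ g. Then g−g_k = O(g^{2/3}).

If this remainder is at least g_2, subtract from it the largest possible g_l. We have ν(g_l) = O(g^{4/9}) by Theorem 1, and the new remainder is O(g^{4/9}). So (8) gives

$$\nu(g)\le 6k(k+1)+O(g^{4/9})=(54g^2)^{1/3}+O(g^{4/9}).$$

The lower bound on g(n) follows. ∎

## 5. Almost disjoint triangles

We now prove Theorem 3. The notation of this section is independent of the previous ones.

We construct L⁶ segments with O(L³) endpoints and O(L⁵) midpoints. We then open each segment into a thin triangle, in such a way that all crossings disappear. Finally, in the spirit of [KS], we take L² nearby copies of the endpoints while reusing the midpoints.

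Write points of ℝ³ as (z,t), with z ∈ ℝ² and *height* t.

### Step 1: segments

Let S = {1,…,L} × {1,…,L²}. For a pair (a,c) ∈ S × S put

$$b=\frac{a+c}2,\qquad v=(\xi,\eta)=\frac{c-a}2,\qquad \kappa=\eta-\xi^2 .$$

Primes denote the same quantities for a second pair (a′,c′). For a vector e ∈ ℝ², to be chosen below, put

$$\tilde a=a+(a_1^2+a_2)\,e,\qquad \tilde c=c+(c_1^2-c_2)\,e,\qquad \tilde b=\frac{\tilde a+\tilde c}2,\qquad \tilde v=\frac{\tilde c-\tilde a}2 .$$

Let σ(a,c) be the segment from $(\tilde a,-1)$ to $(\tilde c,1)$. Its point at height t is (z(t)+ζ(t)e, t), where z(t) = b+tv and

$$\zeta(t)=\tfrac{1-t}2(a_1^2+a_2)+\tfrac{1+t}2(c_1^2-c_2).$$

Substituting a = z(t)−(1+t)v and c = z(t)+(1−t)v gives the identity

$$\zeta(t)=z_1(t)^2-t\,z_2(t)-(1-t^2)\,\kappa .\tag{9}$$

In particular, the midpoint of σ(a,c) depends only on (b,κ). The integers 2b_1 and 2b_2 take at most 2L and 2L² values respectively. The integer 4κ lies strictly between −3L² and 2L². So there are at most 20L⁵ midpoints.

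Choose e with the following three properties.

- **(E1)** If two of the segments meet at height t, then z(t) = z′(t) and ζ(t) = ζ′(t).
- **(E2)** The points $\tilde a$, for a ∈ S, have distinct first coordinates. So do the points $\tilde c$.
- **(E3)** If κ = κ′ and ξ ≠ ξ′, then $\tilde v-\tilde v'$ is nonzero and has slope strictly between 2ξ and 2ξ′.

Such an e exists. For (E1), the vector (z(t)−z′(t), ζ(t)−ζ′(t)) ∈ ℝ³ is affine in t, so it stays in a linear subspace of dimension at most 2. A violation of (E1) puts (−e,1) in that subspace, which confines e to a line. So (E1) holds outside finitely many lines. Property (E2) excludes finitely many values of e_1. Property (E3) holds at e = 0, where the slope is ξ+ξ′, and hence holds for all small e.

By (E1), any two distinct pairs (a,c) and (a′,c′) fall under one of three cases:

- **(α)** their segments are disjoint;
- **(β)** a = a′ or c = c′;
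- **(γ)** their segments meet at a height t_0 with |t_0| < 1.

### Step 2: triangles

For ε > 0, let T = T(a,c) be the triangle with vertices

$$P_a=\big(\tilde a+\varepsilon(1,-2a_1),\,-1\big),\qquad Q_c=\big(\tilde c+\varepsilon(1,2c_1),\,1\big),\qquad R=(\tilde b,0).$$

Giving P_a, Q_c and R the weights (u−t)/2, (u+t)/2 and 1−u, we see that T consists of the points

$$\Big(\tilde b+t\tilde v+\varepsilon\,\big(u,\ 2tb_1+2u\xi\big),\ t\Big),\qquad |t|\le u\le1.\tag{10}$$

Let π(z_1,z_2,t) = (z_1,t) be the projection along w = (0,1,0). By (10), πT is a nondegenerate triangle. We now examine T and T′ = T(a′,c′) in each case.

*Case (α).* For small ε the triangles are disjoint.

*Case (β).* Suppose a = a′; the case c = c′ is symmetric. As ε → 0, both edge vectors of πT at πP_a tend to positive multiples of $(\tilde v_1,1)$. Those of πT′ tend to positive multiples of $(\tilde v_1',1)$. By (E2) we have $\tilde v_1\ne\tilde v_1'$. So for small ε,

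$$\pi T\cap\pi T'=\{\pi P_a\}.\tag{11}$$

*Case (γ).* By (E1) and (9) we have κ = κ′. Also ξ ≠ ξ′, since otherwise v = v′, and then z(t_0) = z′(t_0) would give b = b′. Furthermore,

$$\tilde b-\tilde b'=-t_0(\tilde v-\tilde v'),\qquad b_1-b_1'=-t_0(\xi-\xi').$$

Suppose that T and T′ have a common point, with parameters (t,u) and (t,u′) in (10). Subtracting the two expressions gives

$$(t-t_0)(\tilde v-\tilde v')+\varepsilon\big[(u-tt_0)(1,2\xi)-(u'-tt_0)(1,2\xi')\big]=0 .$$

Let s be the slope of $\tilde v-\tilde v'$. Applying the linear form (z_1,z_2) ↦ z_2−sz_1, we get

$$(u-tt_0)(2\xi-s)+(u'-tt_0)(s-2\xi')=0 .$$

By (E3), the numbers 2ξ−s and s−2ξ′ are nonzero and have the same sign. Both u−tt_0 and u′−tt_0 are at least |t|(1−|t_0|) ≥ 0. So both vanish, which forces t = u = u′ = 0. Thus T and T′ are disjoint, or they meet only in a common vertex R = R′.

Fix ε small enough for all of the finitely many pairs.

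### Step 3: copies

For δ > 0 and r = 1,…,L², let

$$T^r(a,c)=\operatorname{conv}\{P_a+r\delta w,\ \ Q_c+r\delta w,\ \ R\}.$$

The projection π maps T^r bijectively onto πT. We claim that for small δ these L⁸ triangles are pairwise almost disjoint. By Step 2, there are four situations.

1. *Two copies of the same T.* The points of T^r have the form
$$R+\lambda(P_a-R)+\mu(Q_c-R)+(\lambda+\mu)\,r\delta w,\qquad \lambda,\mu\ge0 .$$
The vectors P_a−R, Q_c−R and w are linearly independent. So two different copies meet only in R.

2. *T and T′ are disjoint.* Their copies are disjoint for small δ.

3. *T and T′ meet only in R = R′.* The directions from R into T and into T′ form two disjoint compact arcs on the unit sphere. These arcs stay disjoint for small δ, so the copies meet only in R.

4. *Case (β), say with a = a′.* By (11), a common point of a copy of T and a copy of T′ lies over πP_a. The only point of either copy over πP_a is a vertex. So the copies are disjoint or meet only in a common vertex.

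The triangles use at most 2·L³·L² + 20L⁵ = 22L⁵ vertices. Hence f(22L⁵) ≥ L⁸. Since f is nondecreasing, f(n) = Ω(n^{8/5}). ∎

## References

[GSW] G. Gévay, E. Schulte and J. M. Wills, *The regular Grünbaum polyhedron of genus 5*, Adv. Geom. 14 (2014); arXiv:1212.6588.

[JJST] W. Jaco, J. Johnson, J. Spreer and S. Tillmann, *Bounds for the genus of a normal surface*, Geom. Topol. 20 (2016); arXiv:1411.6413.

[KS] Gy. Károlyi and J. Solymosi, *Almost disjoint triangles in 3-space*, Discrete Comput. Geom. 28 (2002), 577–583.

[MSW] P. McMullen, Ch. Schulz and J. M. Wills, *Polyhedral 2-manifolds in E³ with unusually large genus*, Israel J. Math. 46 (1983), 127–144.

[NSW] E. Nevo, F. Santos and S. Wilson, *Many triangulated odd-dimensional spheres*, Math. Ann. 364 (2016), 737–762; arXiv:1408.3501.

[R] G. Ringel, *Map Color Theorem*, Springer, 1974.

[SW] J. Solymosi and C. Wong, *Intersecting hexagons in 3-space*, arXiv:1705.01272.

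[SZ] M. W. Schmitt and G. M. Ziegler, *Ten problems in geometry*, in: Shaping Space (M. Senechal, ed.), Springer, 2013.

[Z] G. M. Ziegler, *Polyhedral surfaces of high genus*, in: Discrete Differential Geometry, Oberwolfach Seminars 38, Birkhäuser, 2008, 191–213; arXiv:math/0412093.
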